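\documentclass[11pt,letterpaper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,citecolor=blue,linkcolor=magenta]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\T}{\mathrm{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\val}{\mathrm{val}}
\newcommand{\sdp}{\mathrm{sdp}}
\newcommand{\gauss}{\mathrm{gauss}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Gap}[2]{\mathsf{SignedCSP}(\F)[#1,#2]}
\newcommand{\Dy}{\mathcal{D}_{\mathrm{yes}}}
\newcommand{\Dn}{\mathcal{D}_{\mathrm{no}}}
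\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A Dichotomy Theorem for Semi-Streaming CSPs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A semi-streaming algorithm reads the constraints of an $n$-variable constraint satisfaction problem (CSP) a small number of times and stores $n\cdot\poly(\log n)$ bits. With nonnegative weights, it can approximate the optimum by sampling. With signed weights, which arise when one asks for the advantage over a random assignment, sampling fails, but the algorithm can still solve a semidefinite relaxation. We prove that this is optimal, with no complexity assumption and no limit on running time. Fix any family of binary predicates that contains equality, and consider instances whose constraint matrix has spectral norm at most $1$. Let $\vartheta$ be the integrality gap curve of the relaxation, and let $c\in(0,1)$.
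\begin{enumerate}
\item If $s<\vartheta(c)$, then value at least $c$ can be distinguished from value at most $s$ with $O(\log^2 n)$ passes and $O(n\log n)$ bits of memory.
\item If $\vartheta(c)<s<c$, then every $p$-pass algorithm for this task needs $\Omega(n^2/p)$ bits.
\end{enumerate}
We also show that $2/\pi$ is the exact semi-streaming approximation ratio for maximizing a positive semidefinite form over the hypercube, and that any constant-factor approximation of the Max-Cut advantage needs $\Omega(n^2/p)$ bits. The lower bounds come from a communication game in which the players hold Gaussian matrices whose column spans hide vectors with pairwise independent signs. We prove a quadratic lower bound for this game with any number of rounds.
\end{abstract}

\tableofcontents

\section{Introduction}

The limits of approximating constraint satisfaction problems (CSPs) are often described by convex relaxations. For polynomial time, the relevant relaxation is a semidefinite program (SDP) \cite{Rag08}. For multi-pass streaming with very little memory, Fei, Minzer and Wang \cite{FMW25} showed that it is a linear program (LP). This paper proves a dichotomy for near-linear memory and signed weights, where the threshold turns out to be an SDP.

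\subsection{Signed Constraint Satisfaction Problems}

\begin{definition}\label{def:csp}
A \emph{template} $\F$ consists of a finite alphabet $\Sigma\subseteq\R^k$ whose longest vector has length $1$, and a finite set of $k\times k$ matrices that is closed under transposition and whose span contains the identity. An \emph{instance} on $n$ variables is a list of constraints $(u,v,M,w)$, where $u,v\in[n]$, $M$ is a matrix of $\F$, and $w\in\R$. On an assignment $x\in\Sigma^n$, this constraint pays $w\cdot x_u^{\top}Mx_v$. The total payoff is $x^\top Ax$ for a symmetric $nk\times nk$ matrix $A$, with which we identify the instance. Its \emph{value} is
\[
\val(A):=\frac1n\max_{x\in\Sigma^n}x^\top Ax .
\]
The instance is \emph{normalized} if $\|A\|\le1$, where $\|\cdot\|$ is the spectral norm. The problem $\Gap{c}{s}$ is to distinguish $\val(A)\ge c$ from $\val(A)\le s$ on normalized instances.
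\end{definition}

Every family of binary predicates over $[k]$ that includes equality is a template: take $\Sigma$ to be the standard basis and the matrices to be the truth tables. Taking $\Sigma=\{\pm1\}$ gives Boolean quadratic programming. Taking the identity as the only matrix gives kernel clustering and Potts models. Because of cancellations, a normalized instance can have total absolute weight of order $n^{3/2}$, as in the Sherrington--Kirkpatrick model.

In a stream there are $\poly(n)$ constraints, and the weights are integer multiples of $n^{-O(1)}$ of size at most $n^{O(1)}$. A pair $(u,v)$ may occur several times, and $u=v$ is allowed. Algorithms are randomized and must succeed with probability $2/3$. Only their passes and memory are limited.

\subsubsection{Signed CSPs in Polynomial Time}
If $A$ is positive semidefinite, an SDP approximates $\max_{x\in\{\pm1\}^n}x^\top Ax$ with ratio $2/\pi$ \cite{Nes98}, and doing better is NP-hard \cite{BRS15}. An SDP also approximates the advantage of Max-Cut over a random cut within a logarithmic factor \cite{CW04}. Khot and O'Donnell \cite{KO09} gave integrality gaps and Unique Games hardness for this problem, and Khot and Naor \cite{KN09} studied kernel clustering. These hardness results say nothing about algorithms that may run for exponential time.

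\subsubsection{CSPs in Streams}
The streaming literature has concentrated on nonnegative weights and sublinear memory \cite{KKS15,KK19,CGSV24}. The theorem of \cite{FMW25} says that the basic LP can be matched with constantly many passes and logarithmic space, while beating it requires $\Omega(n^{1/3}/p)$ space. The bound was raised to $\Omega(\sqrt n/p)$ in \cite{FMW26}, and to $\Omega(n)$ for one pass in \cite{FMW26,STV26}. The work \cite{FMW26} also proves an $\Omega(n/p)$ bound for predicates that support pairwise independence. For a constant gap, no bound of this kind can exceed $O(n\log n)$, because a sample of $O(n)$ constraints preserves the value.

\subsubsection{A Dichotomy at the SDP?}
Semidefinite programming has appeared in this area as an algorithmic tool. Singer, Tulsiani and Velusamy \cite{STV25} point out that it appears to be available with polynomially many passes. Fei and Rubinfeld \cite{FR26} use it to analyze a streaming bipartiteness tester. Is there a streaming regime in which it is also \emph{optimal}, as in Raghavendra's theorem? Signed instances are a natural place to look. They cannot be sampled down to linear size, yet their SDP can be solved in near-linear space.

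\subsection{Main Result}

Let $\vartheta_\F(c)$ be the infimum of the values of normalized instances whose SDP value is at least $c$. The SDP is written out in Section~\ref{sec:threshold}.

\begin{theorem}\label{thm:main}
For every template $\F$, the function $\vartheta_\F$ is nondecreasing and continuous on $(0,1)$, and the following hold for every $c\in(0,1)$.
\begin{enumerate}
\item[(1)] If $s<\vartheta_\F(c)$, then $\Gap cs$ has an algorithm with $O(\log^2n)$ passes and $O(n\log n)$ bits of memory.
\item[(2)] If $\vartheta_\F(c)<s<c$, then every $p$-pass algorithm for $\Gap cs$ uses $\Omega(n^2/p)$ bits of memory.
\end{enumerate}
The implicit constants depend on $\F$, $c$ and $s$.
\end{theorem}

The whole matrix fits in $O(n^2\log n)$ bits. So, with polylogarithmically many passes, the memory jumps at the SDP threshold from near-linear to within logarithmic factors of storing everything. With $n\cdot\poly(\log n)$ bits, crossing the threshold takes $n/\poly(\log n)$ passes. Item (1) uses standard methods, and the main contribution is item (2).

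\subsubsection{Examples: Positive Semidefinite Forms and Max-Cut}
The next two results are multiplicative and need no normalization promise.

\begin{theorem}\label{thm:psd}
Fix $\eps>0$. For positive semidefinite $A$, the quantity $\max_{x\in\{\pm1\}^n}x^\top Ax$ can be approximated with ratio $2/\pi-\eps$ using $\poly(\log n)$ passes and $n\cdot\poly(\log n)$ bits. Every $p$-pass algorithm with ratio $2/\pi+\eps$ uses $\Omega(n^2/p)$ bits.
\end{theorem}

\begin{theorem}\label{thm:cut}
Fix $C\ge1$. Every $p$-pass algorithm that approximates $\mathrm{maxcut}(G)-|E(G)|/2$ within a factor $C$, on insertion-only streams of multigraphs with $n$ vertices and $\poly(n)$ edges, uses $\Omega(n^2/p)$ bits.
\end{theorem}

\subsubsection{Discussion: Planted Problems}
The hard instances behind Theorem~\ref{thm:psd} hide a nearly Boolean vector in a random subspace. This planted problem has been studied through low-degree polynomials \cite{BKW20} and sum-of-squares \cite{GJJ20}. It is a form of non-Gaussian component analysis, for which the closest memory lower bounds concern streams of samples. Dudeja and Hsu \cite{DH22} prove multi-pass trade-offs for estimation. Gupta, Pensia and Vedantam \cite{GPV26} prove superlinear single-pass bounds for testing. Our bound is for testing with a constant-strength signal, allows any number of rounds, and divides the input by coordinates rather than by samples.

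Other related lower bounds concern planted substructures \cite{GHPS26}, linear sketches of operator norms \cite{KMW18}, and one-pass algorithms that output a near-optimal cut \cite{LNSW26}.

\subsection{Techniques}

\subsubsection{From an Integrality Gap to a Game}
Like \cite{FMW25}, we blow up a fixed gap instance. Each copy of a variable receives a Gaussian vector, and the interaction of two copies is multiplied by the inner product of their vectors. With independent Gaussians, every assignment amounts to a Gaussian rounding of the original instance, so the value is at most the integral value. This generalizes the Gaussian gap instances of \cite{AN06,KO09}. If we plant the local distributions of the SDP solution along a few hidden directions, the value rises to the SDP value.

We divide the coordinates of the Gaussian vectors among $K$ players. The planted distributions match a Gaussian in their first two moments, which lets us make the players' hidden projections pairwise independent. Pairwise independence thus plays the role that one-wise independence plays for the LP.

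\subsubsection{The Lower Bound for the Game}
A rectangle determines a density $g_j$ for the hidden projection of each player $j$. Its likelihood ratio is a multilinear form in $g_1,\dots,g_K$. These densities are far from uniform, since a player can reveal many columns of her matrix. They do have two useful properties. They lie in $L^{1+\alpha}$ for a small $\alpha>0$, and their Fourier coefficients decay geometrically up to linear degree.

We bound the form from below by truncating each density, at rapidly increasing heights. We then replace the truncated densities by low-degree polynomials, one at a time. The main step, Lemma~\ref{lem:mixed}, shows that the polynomials already inserted do not amplify the next error. It uses pairwise independence to measure their coefficients in $\ell^3$ instead of $\ell^2$. At the end we are left with a low-degree likelihood ratio, which is close to $1$ by a second moment calculation of the type surveyed in \cite{KWB19}.

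\subsection{Open Problems}
\begin{enumerate}
\item \textbf{Templates without equality.} Our reduction adds and subtracts the identity matrix, so it does not cover bipartite problems. Is Grothendieck's constant the semi-streaming threshold for the $\infty\to1$ norm?
\item \textbf{Higher arity.} Theorem~\ref{thm:main} concerns binary constraints only. What is the threshold for signed constraints on three or more variables?
\item \textbf{Nonnegative weights.} Our results do not determine the threshold for ordinary Max-CSPs in $n^{0.99}$ space.
\item \textbf{Simple instances.} Do the lower bounds survive if each pair of variables occurs once, or if the order is random?
\end{enumerate}

\section{Preliminaries}

\subsection{Notation}
We write $|\cdot|$ for Euclidean length, $\|\cdot\|_F$ for the Frobenius norm, and $\gamma$ for the standard Gaussian measure. Densities and $L^a$ norms on a finite set refer to the uniform measure.

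Let $\Omega:=\{\pm1\}\times\mathbb Z_q$. Cut $[0,\infty)$ into $q$ intervals that are equally likely under $|N(0,1)|$. Let $Q(t)\in\Omega$ record the sign of $t$ and the interval containing $|t|$, which we call its \emph{magnitude}. Then $Q(N(0,1))$ is uniform. We apply $Q$ to vectors coordinatewise.

A character of the group $\Omega$ is \emph{odd} if it changes sign when the first coordinate does. A character $\chi$ of $\Omega^m$ is a tuple of characters of $\Omega$, and $|\chi|$ counts its nontrivial entries. We write $\hat f(\chi)=\E[f\bar\chi]$, and $f^{=t}$ for the part of $f$ with $|\chi|=t$. The noise operator is $\T_zf:=\sum_tz^tf^{=t}$, for $z\in\mathbb C$.

\subsection{Standard Inequalities}
\begin{enumerate}
\item[(F1)] \emph{Hypercontractivity} \cite[Chapters 9, 10]{OD14}. For every $q$ and $\alpha\in(0,1)$ there is $\rho_0\in(0,1)$ such that $\|\T_{\rho_0}f\|_2\le\|f\|_{1+\alpha}$ for all $m$ and all $f:\Omega^m\to\mathbb C$. Also, $\|P\|_2\le9\|P\|_1$ for real polynomials $P$ of degree at most $2$ on a Boolean cube.
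\item[(F2)] \emph{The transport inequality, in dual form} \cite{Tal96,BG99}. If $\varphi$ is $\gamma$-integrable and $\psi(x)\le\varphi(x')+|x-x'|^2/2$ for all $x,x'$, then $\int e^\psi d\gamma\le\exp(\int\varphi\,d\gamma)$.
\item[(F3)] \emph{Random matrices} \cite{Ver18}. For $a\le b$, the singular values of a standard Gaussian $a\times b$ matrix lie in $\sqrt b\pm(\sqrt a+t)$ with probability at least $1-2e^{-t^2/2}$. The empirical second moment matrix of $N\ge b$ i.i.d.\ subgaussian vectors in $\R^b$ is within $C\sqrt{b/N}$ of its mean in spectral norm, with probability at least $1-2e^{-b}$. Here $C$ depends only on the subgaussian norm.
\item[(F4)] \emph{Maximal correlation} \cite{Geb41}. If $X,Y$ are jointly Gaussian with correlation $\varrho$, $|f|,|g|\le1$ and $\E f(X)=0$, then $|\E f(X)g(Y)|\le|\varrho|$.
\item[(F5)] \emph{Matrix multiplicative weights} \cite{AK16}. Let $M_1,\dots,M_T$ be symmetric $b\times b$ matrices of norm at most $1$, and let $\eta\in(0,1]$. Let $\varrho_t$ be $\exp(\eta\sum_{t'<t}M_{t'})$ scaled to trace $1$. Then $\sum_t\ip{M_t}{\varrho-\varrho_t}\le\eta T+\eta^{-1}\ln b$ for every $\varrho\succeq0$ of trace $1$.
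\item[(F6)] \emph{The Powers--St\o rmer inequality} \cite{PS70}. For positive semidefinite $b\times b$ matrices, $\|X^{1/2}-Y^{1/2}\|_F^2\le\tr|X-Y|\le\sqrt b\,\|X-Y\|_F$.
\end{enumerate}

\section{The Semidefinite Threshold}\label{sec:threshold}

\subsection{The Relaxation}
Let $\mathcal P$ be the convex hull of the matrices $\binom1\sigma\binom1\sigma^{\!\top}$ for $\sigma\in\Sigma$.

\begin{definition}
An \emph{SDP solution} consists of a unit vector $e$ and matrices $V_1,\dots,V_n$ with $k$ rows each, whose rows lie in the same space as $e$, such that
\[
\binom{e^\top}{V_v}\binom{e^\top}{V_v}^{\!\top}\in\mathcal P\qquad\text{for all }v\in[n].
\]
Stacking the $V_v$ into a matrix $V$, its value is $\frac1n\tr(V^\top AV)$. The maximum value is $\sdp(A)$.
\end{definition}

The constraint says that some distribution $\nu_v$ on $\Sigma$ has mean $V_ve$ and second moment matrix $V_vV_v^\top$. Hence $\sdp(A)\ge\val(A)$. This is the standard vector relaxation, with one local distribution per variable. For $\Sigma=\{\pm1\}$ it is the Goemans--Williamson program.

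\begin{definition}
For $c\in[0,1]$, let $\vartheta_\F(c):=\inf\{\val(A):\|A\|\le1,\ \sdp(A)\ge c\}$. The infimum is over instances of all sizes with real weights.
\end{definition}

The instance $A=cI$ shows that $-1\le\vartheta_\F(c)\le c$, and $\vartheta_\F$ is clearly nondecreasing. A disjoint union of normalized instances is normalized. Its value is the size-weighted average of their values, and its SDP value is at least the average of their SDP values. So $\vartheta_\F$ is convex, as in \cite{FMW25}, and hence continuous on $(0,1)$.

\subsection{Main Results}

\begin{theorem}[Algorithm]\label{thm:alg}
For every $\F$ and $\eps>0$, there is an algorithm with $O(\log^2n)$ passes and $O(n\log n)$ bits of memory that estimates $\sdp(A)$ within $\pm\eps$ on normalized instances.
\end{theorem}

\begin{theorem}[Hardness]\label{thm:hard}
Fix a normalized instance $A$ of $\F$ and $\eps>0$. Every $p$-pass algorithm for $\Gap{\sdp(A)-\eps}{\val(A)+\eps}$ uses $\Omega(n^2/p)$ bits of memory.
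\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $s<\vartheta_\F(c)$, choose $c'<c$ with $s<\vartheta_\F(c')$. Yes-instances have SDP value at least $c$, and no-instances have SDP value below $c'$. Theorem~\ref{thm:alg} separates them. If $\vartheta_\F(c)<s<c$, choose $c'\in(c,1)$ with $\vartheta_\F(c')<s$. Some normalized $A$ has $\sdp(A)\ge c'$ and $\val(A)<s$. Apply Theorem~\ref{thm:hard} with a small $\eps$.
\end{proof}

\section{The Semi-Streaming Algorithms}

One pass multiplies $A$ by any stored collection of vectors. Both algorithms access $A$ only in this way. They follow the first-order SDP solvers of \cite{AK16,LP20,CDST19}.

\subsection{Normalized Instances}
We work in $\R^{nk+2}$. It has a coordinate $0$, a block of $k$ coordinates for each variable, and one slack coordinate. Pad $A$ with zeros. Define $E_vy:=(y_0/\sqrt n,\,y_v)\in\R^{k+1}$, so that $\sum_vE_v^\top E_v\preceq I$. For a large constant $L$ and $Y\succeq0$ of trace $2n$, put
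\[
\Psi(Y):=\frac1n\Big(\ip AY-L\sum_v\mathrm{dist}_F(E_vYE_v^\top,\mathcal P)\Big).
\]
Take the Gram matrix of $\sqrt n\,e$ and the rows of an optimal $V$, and fill up its trace in the slack coordinate. This gives $Y^*$ with $\Psi(Y^*)=\sdp(A)$. The converse is a robustness statement in the spirit of \cite{RS09}.

\begin{lemma}\label{lem:robust}
Every $Y\succeq0$ of trace $2n$ has $\Psi(Y)\le\sdp(A)+O_k(1/L)$.
\end{lemma}
\begin{proof}
Write $Y=ZZ^\top$ with $Z$ square, and let $Z_v=E_vZ$. All the $Z_v$ have the same first row $z$. Let $P_v\in\mathcal P$ be nearest to $Z_vZ_v^\top$, at distance $\delta_v$, and let $\bar\delta$ be the average of the $\delta_v$.

Write $Z_v=(Z_vZ_v^\top)^{1/2}O_v$, where $O_v$ has orthonormal rows, and put $Z'_v=P_v^{1/2}O_v$. By (F6), $\|Z_v-Z'_v\|_F=O_k(\sqrt{\delta_v})$. The first row $e_v$ of $Z'_v$ is a unit vector. If $e$ is a unit vector nearest to $z$, then $|e-e_v|\le2|z-e_v|=O_k(\sqrt{\delta_v})$. Apply to the rows of $Z_v'$ a plane rotation that takes $e_v$ to $e$.

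The result is an SDP solution at total Frobenius distance $O_k(\sqrt{n\bar\delta})$ from the $Z_v$. Since $\|A\|\le1$, we get $\Psi(Y)\le\sdp(A)+O_k(\sqrt{\bar\delta})-L\bar\delta\le\sdp(A)+O_k(1/L)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
Fix a small constant $\eta$, a large constant $b$, and $T=\lceil\eta^{-2}\ln(nk+2)\rceil$. In round $t=1,\dots,T$, do the following.
\begin{enumerate}
\item Let $Y_t$ be $\exp\big(\frac{\eta}{1+L}\sum_{t'<t}M_{t'}\big)$ scaled to trace $2n$. Let $\bar Y_t$ be the average of $Y_t^{1/2}\xi\xi^\top Y_t^{1/2}$ over $b$ fresh uniform sign vectors $\xi$. Let $\hat Y_t$ be $\bar Y_t$ scaled to trace $2n$.
\item For each $v$, find a symmetric $\Theta_{t,v}$ with $\|\Theta_{t,v}\|_F\le1$ such that, at $X=E_v\hat Y_tE_v^\top$,
\[
\mathrm{dist}_F(X,\mathcal P)=\ip{\Theta_{t,v}}X-\max_{P\in\mathcal P}\ip{\Theta_{t,v}}P.
\]
\item Put $M_t=A-L\sum_vE_v^\top\Theta_{t,v}E_v$, and compute $\Psi(\hat Y_t)$.
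\end{enumerate}
The output is $\max_t\Psi(\hat Y_t)$. By Lemma~\ref{lem:robust}, it is at most $\sdp(A)+O(1/L)$.

For the other direction, note that $\|M_t\|\le1+L$. There is a number $a_t$ such that $n\Psi(Y)\le\ip{M_t}Y+a_t$ for all $Y$, with equality at $\hat Y_t$. By (F5), the average of $\ip{M_t}{Y^*-Y_t}$ over $t$ is at most $4\eta(1+L)n$.

For a uniform sign vector $\xi$ and a fixed symmetric $X$, the variance of $\xi^\top X\xi$ is at most $2\|X\|_F^2$. Hence each of
\[
|\ip A{\bar Y_t-Y_t}|,\qquad\sum_v\|E_v(\bar Y_t-Y_t)E_v^\top\|_F,\qquad|\tr\bar Y_t-2n|
\]
has expectation $O(n/\sqrt b)$. It follows that $\E|\ip{M_t}{\hat Y_t-Y_t}|=O(Ln/\sqrt b)$. By Markov's inequality, with probability $0.9$ the average of $\Psi(\hat Y_t)$ is at least $\sdp(A)-O(L\eta+L/\sqrt b)$. Choosing $L$ first, and then $\eta$ and $b$, makes both errors at most $\eps/2$.

The algorithm stores the sums $\sum_t\Theta_{t,v}$ and $O(b)$ vectors. The matrix in the exponent has norm $O(\log n)$. So a Taylor polynomial of degree $O(\log n)$ applies its exponential with error $n^{-C}$, for any constant $C$, and $O(\log n)$ bits per number suffice. Each round takes $O(\log n)$ passes.
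\end{proof}

\subsection{Positive Semidefinite Forms}

\begin{proof}[Proof of the algorithmic part of Theorem~\ref{thm:psd}]
Assume $A\ne0$, and let $S:=\max\{\ip AX:X\succeq0,\ X_{ii}\le1\}$. The Boolean maximum lies in $[\frac2\pi S,S]$ by \cite{Nes98}, so it suffices to estimate $S$. Fix a small $\delta>0$ and the least even integer $b\ge\delta^{-1}\ln n$. For $u\in\R^n$, define
\[
D=\mathrm{diag}(e^{u_i}),\qquad M=D^{-1/2}AD^{-1/2},\qquad F(u)=\ln\tr D+\tfrac1b\ln\tr M^b .
\]
Since $A\preceq\|M\|D$, we have $S\le e^{F(u)}$. Also $e^{F(0)}\le n\tr A\le nS$.

The gradient of $F$ is $\pi-\omega$, where $\pi$ and $\omega$ are the diagonals of $D/\tr D$ and $\varrho:=M^b/\tr M^b$. Consider a direction given by a diagonal matrix $H$ with $\|H\|\le1$. The second derivative of $\tr M^b$ is a sum of $b^2$ terms $\tr(HM^aHM^{b-a})$, each at most $\tr M^b$ by H\"older's inequality. So the second derivative of $F$ is at most $b+1$.

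Multiplying $M^{b/2}$ by $O(\delta^{-2}\log n)$ random sign vectors estimates all its squared row lengths within $1\pm\delta/3$, with probability $1-n^{-10}$. This estimates $F$, and it estimates the gradient within $\delta$ in $\ell^1$. Start at $u=0$. While the estimated gradient has $\ell^1$ norm at least $3\delta$, subtract $\delta/(b+1)$ times its sign vector from $u$. Each step lowers $F$ by at least $\delta^2/(b+1)$. So after $O_\delta(\log^2n)$ steps we stop, with $\|\pi-\omega\|_1\le4\delta$. Throughout, $\|u\|_\infty=O_\delta(\log n)$, and $\poly(\log n)$ bits per number suffice.

At the final point, let $\Delta$ be diagonal with entries $\min\{1,\sqrt{\pi_i/\omega_i}\}$. The matrix $X=\tr D\cdot D^{-1/2}\Delta\varrho\Delta D^{-1/2}$ is feasible. We have $\|(I-\Delta)\varrho^{1/2}\|_F^2\le4\delta$, and the power mean inequality gives $\ip M\varrho\ge n^{-1/b}(\tr M^b)^{1/b}$. Therefore
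\[
S\ge\ip AX\ge\tr D\,\big(\ip M\varrho-4\sqrt\delta\,\|M\|\big)\ge(1-5\sqrt\delta)\,e^{F(u)} .\qedhere
\]
\end{proof}

\section{From Integrality Gaps to a Communication Game}

\subsection{Pairwise Independent Labels}

\begin{definition}
A \emph{label} is a function $\phi:\Omega^K\to(0,\infty)$ such that $\phi-1$ is a linear combination of characters with at least three odd entries.
\end{definition}

Equivalently, $\phi$ is a positive density under which the magnitudes are uniform and, given the magnitudes, the signs are unbiased and pairwise independent. The next lemma shows that a label can give the sum of its coordinates almost any distribution with the right first two moments. Index $K=rL$ coordinates by $[r]\times[L]$. For $z\in\R^K$, define $\bar z\in\R^r$ by $\bar z_a:=L^{-1/2}\sum_lz_{a,l}$.

\begin{lemma}\label{lem:label}
Let $w\in\R^r$ be a random vector with mean zero and identity covariance. Let $h:\R^r\to\R$ be Lipschitz, and let $\eps>0$. For all large $q$, and then all large $L$, there is a label $\phi$ with the following property. If $z$ has density $\phi(Q(z))$ with respect to $\gamma$, then $\E h(\bar z)\ge\E h(w)-\eps$.
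\end{lemma}
\begin{proof}
By truncating, mollifying and applying an affine normalization, we may assume that $w$ has a smooth, compactly supported density $F$ with respect to $\gamma$. This changes $\E h(w)$ by an arbitrarily small amount. Gaussian integration by parts gives
\begin{equation}\label{eq:moments}
\textstyle\int F\,d\gamma=1,\qquad\int\nabla F\,d\gamma=0,\qquad\int\nabla^2F\,d\gamma=0 .
\end{equation}

Fix the $K$ magnitudes. Let $\beta_{a,l}>0$ be the mean of $|N(0,1)|$ conditioned on the interval given by magnitude $(a,l)$. Put $\lambda_{a,l}=\beta_{a,l}/(\sum_{l'}\beta_{a,l'}^2)^{1/2}=O_q(L^{-1/2})$. For signs $s\in\{\pm1\}^K$, define $S\in\R^r$ by $S_a=\sum_l\lambda_{a,l}s_{a,l}$. For uniform signs, $S$ tends to a standard Gaussian as $L\to\infty$, uniformly in the magnitudes.

Consider the Fourier coefficients of $F(S)$ as a function of the signs. By Taylor's theorem, those of degrees one and two are
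\[
\lambda_{a,l}\big(\E\,\partial_aF(S)+o(1)\big)\qquad\text{and}\qquad\lambda_{a,l}\lambda_{a',l'}\big(\E\,\partial_a\partial_{a'}F(S)+o(1)\big).
\]
Since $\sum\lambda_{a,l}^2=r$, equation \eqref{eq:moments} shows that the part of $F(S)-1$ of degree at most two has $L^2$ norm $o(1)$. By (F1), $|\E(F(S)-1)P|\le o(1)\|P\|_1$ for every $P$ of degree at most two. By the Hahn--Banach theorem, there is a function $u$ of the signs with $\|u\|_\infty=o(1)$ such that $F(S)-1-u$ is orthogonal to all these $P$.

Do this for every choice of magnitudes, and put $\phi:=(1-\delta)(F(S)-u)+\delta$ for a small $\delta>0$. For large $L$ this is a label. Under it, $\E h(S)=\E h(w)+O(\delta)+o(1)$.

It remains to compare $S$ with $\bar z$. The numbers $|z_{a,l}|$ are i.i.d.\ half-normal. Given them, the signs are unbiased and pairwise independent. Thus $\E|\bar z-S|^2=\sum_{a,l}\E(|z_{a,l}|/\sqrt L-\lambda_{a,l})^2$. By the triangle inequality, this is $O(r)\cdot\big(\E(|z_{1,1}|-\beta_{1,1})^2+1/L\big)$, which is small when $q$ and $L$ are large.
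\end{proof}

\subsection{The Hidden Vectors Game}

\begin{definition}
The game has fixed parameters $K$, $q$, $\tau\in(0,1)$, $\kappa\ge1$, and a finite set of labels. Its size parameters satisfy $d\le m\le\kappa d$. Each $i\in[m]$ carries a public label $\phi_i$ from the set. Player $j\in[K]$ receives a matrix $G_j\in\R^{m\times d}$.
\begin{enumerate}
\item Under $\Dn$, all entries are independent standard Gaussians.
\item The distribution $\Dy$ has density $\E_{\omega,\xi}\prod_{i=1}^m\phi_i(y_{1,i},\dots,y_{K,i})$ with respect to $\Dn$, where
\begin{equation}\label{eq:y}
y_j=Q(z_j),\qquad z_j=\sqrt{1-\tau}\,G_j\omega_j+\sqrt\tau\,\xi_j .
\end{equation}
The \emph{hidden vectors} $\omega_j\sim N(0,I_d/d)$ and the noise vectors $\xi_j\sim N(0,I_m)$ are all independent.
\end{enumerate}
The players communicate on a shared blackboard. The \emph{advantage} of a protocol is the absolute difference between its acceptance probabilities under $\Dy$ and $\Dn$.
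\end{definition}

Under $\Dn$, for fixed $\omega$, the signs in $y$ are uniform and independent of the magnitudes. So the product integrates to $1$ for every $\omega$, and $\Dy$ is a probability distribution. Under $\Dy$ the rows are independent given $\omega$. Moreover, the variables $(G_j,\xi_j)$ of any two players have the same joint law as under $\Dn$.

\begin{theorem}\label{thm:cc}
For every choice of the fixed parameters there is $\eta^*>0$ such that protocols with at most $\eta^*d^2$ bits of communication have advantage $o(1)$ as $d\to\infty$.
\end{theorem}

We prove this theorem in Sections~\ref{sec:cc} and~\ref{sec:lemmas}.

\subsection{The Blow-Up}

Fix a normalized instance $A$ on $n_0$ variables and an SDP solution of value $c$. Choose coordinates in $\R^{1+r}$, with $r\ge1$, so that $e$ is the first basis vector. Then $V_v=(\mathsf m_v\mid U_v)$, where $\nu_v$ has mean $\mathsf m_v$ and covariance $U_vU_v^\top$. Set $\iota=1$. If all the $\mathsf m_v$ vanish, we also allow $\iota=0$.

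Let $B=(A+I)^{1/2}$, with block rows $B_v$, and let $h(b):=\max_{\sigma\in\Sigma}\big(2\ip\sigma b-|\sigma|^2\big)$. Define
\[
\gauss_\iota(A):=\frac1{n_0}\sup_\zeta\ \E\Big[\sum_vh(B_v\zeta)-|\zeta|^2\Big],
\]
where $\zeta$ ranges over Gaussian vectors in $\R^{n_0k}$, centered ones if $\iota=0$. The expression in brackets equals
\[
\max_{x\in\Sigma^{n_0}}\big(2\ip{Bx}\zeta-|\zeta|^2-|x|^2\big)\le\max_x\big(|Bx|^2-|x|^2\big)=n_0\val(A).
\]
Hence $\gauss_\iota(A)\le\val(A)$.

Take $m=n_0N$, and index the rows of the game by $(v,t)\in[n_0]\times[N]$. Let $g_{v,t}\in\R^{1+Kd}$ consist of the number $\iota$ followed by row $(v,t)$ of each player's matrix. The \emph{blow-up} $\tilde A$ is the instance on $m$ variables with blocks
\begin{equation}\label{eq:blowup}
\tilde A_{(v,t),(v',t')}:=\frac{\ip{g_{v,t}}{g_{v',t'}}}N\,(A+I)_{v,v'}-\mathbf 1\{(v,t)=(v',t')\}\,I_k .
\end{equation}
These blocks lie in the span of $\F$, because $I_k$ does. The inner product is a sum over the players, so $\tilde A$ is a public matrix plus one \emph{share} per player.

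\begin{proposition}\label{prop:reduction}
For every $\delta\in(0,1/4)$ there are $K,q,\tau$ and labels $\phi_v$, $v\in[n_0]$, such that the following holds for every sufficiently large constant $C_*$. Let $d=\lfloor N/C_*\rfloor$, and give row $(v,t)$ the label $\phi_v$. Then, with probability $1-o(1)$ as $N\to\infty$:
\begin{enumerate}
\item[(1)] under either distribution, $-I\preceq\tilde A\preceq(1+2\delta)I$;
\item[(2)] under $\Dn$, $\val(\tilde A)\le\gauss_\iota(A)+\delta$;
\item[(3)] under $\Dy$, $\val(\tilde A)\ge c-\delta$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textbf{Step 1: the labels.} Let $\sigma\sim\nu_v$, let $\zeta\in\R^r$ be an independent standard Gaussian, and let $U_v^+$ be the pseudoinverse. Put
\[
w_v:=U_v^+(\sigma-\mathsf m_v)+(I-U_v^+U_v)\zeta .
\]
Then $w_v$ has mean zero and identity covariance, and $\E\big[\sigma\binom1{w_v}^{\!\top}\big]=V_v$. Define the Lipschitz function $h_v(w):=h\big(B_vBV\binom1w\big)$. Using the coupled letter $\sigma$ in the maximum that defines $h$ gives
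\begin{equation}\label{eq:complete}
\sum_v\E h_v(w_v)\ge2\|BV\|_F^2-\|V\|_F^2=\|BV\|_F^2+n_0c .
\end{equation}
Apply Lemma~\ref{lem:label} to each pair $(w_v,h_v)$, with error $\delta/4$ and common $q$ and $L$. This gives the labels $\phi_v$, with $K=rL$. The small constant $\tau$ is fixed in Step 5, independently of $C_*$.

\medskip\noindent\textbf{Step 2: the norm.} We have $\tilde A+I=\tilde B\tilde B^\top$, where $\tilde B$ has block rows $B_v\otimes g_{v,t}^\top/\sqrt N$. Condition on $\omega$ in the yes case. In both cases, the vectors $g_{v,t}$ with a given $v$ are i.i.d. They are subgaussian because $\phi_v$ is bounded. Their second moment matrix is at most $I$, by pairwise independence of the players. By (F3), for large $C_*$ we have with probability $1-o(1)$ that
\begin{equation}\label{eq:cov}
\Xi_v:=\frac1N\sum_tg_{v,t}g_{v,t}^\top\preceq(1+\delta)I\qquad\text{for all }v .
\end{equation}
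Then $\tilde B^\top\tilde B=\sum_vB_v^\top B_v\otimes\Xi_v\preceq2(1+\delta)I$, which proves (1).

\medskip\noindent\textbf{Step 3: a formula for the value.} Write $|\tilde B^\top x|^2=\max_W\big(2\sqrt N\ip{\tilde B^\top x}W-N\|W\|_F^2\big)$, where $W\in\R^{n_0k\times(1+Kd)}$. Maximizing over $x$ first gives
\[
n_0\val(\tilde A)=\max_WH(W),\qquad H(W):=\frac1N\sum_{v,t}h(B_vWg_{v,t})-\|W\|_F^2 .
\]
When (1) holds, the maximum is attained in the ball $\|W\|_F^2\le4n_0$.

\medskip\noindent\textbf{Step 4: soundness.} Under $\Dn$, each $Wg_{v,t}$ is a Gaussian vector with mean squared length at most $\|W\|_F^2$. It is centered if $\iota=0$. Hence $\E H(W)\le n_0\gauss_\iota(A)$.

For a fixed $W$ in the ball, Gaussian concentration shows that $H(W)$ exceeds its mean by $\delta/2$ with probability at most $e^{-\Omega(N)}$. Under \eqref{eq:cov}, $H$ is $O(1)$-Lipschitz on the ball. A net on which $H$ is approximated within $\delta/2$ therefore has size $e^{O(d)}$. These implicit constants do not depend on $C_*$. A union bound proves (2) for large $C_*$.

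\medskip\noindent\textbf{Step 5: completeness.} Condition on $\omega$. With probability $1-o(1)$, all the lengths $|\omega_j|$ are $1+o(1)$. For a row $(v,t)$, let $z'\in\R^K$ list the numbers $(G_j\omega_j)_{v,t}$, and let $z$ list their noisy versions from \eqref{eq:y}. Choose $W$ so that $Wg_{v,t}=BV\binom\iota{\bar z'}$. The $r$ linear forms $\bar z'_a$ have disjoint supports and norm $1+o(1)$. Thus $\|W\|_F^2=\|BV\|_F^2+o(1)$. Also $h(B_vWg_{v,t})=h_v(\bar z')$, since the first column of $V$ vanishes when $\iota=0$.

Pairwise independence gives $\E|\bar z'-\bar z|^2=O(r\tau)$. We fix $\tau$ so that $\E h_v(\bar z')\ge\E h_v(\bar z)-\delta/4$. The law of $z$ converges to the law in Lemma~\ref{lem:label}, with uniformly Gaussian tails. So $\E h_v(\bar z')\ge\E h_v(w_v)-\delta/2-o(1)$. The rows are independent, so Chebyshev's inequality and \eqref{eq:complete} give $H(W)\ge n_0(c-\delta)$ with probability $1-o(1)$.
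\end{proof}

\subsection{The Streaming Lower Bounds}

\begin{proof}[Proof of Theorem~\ref{thm:hard}]
Apply Proposition~\ref{prop:reduction} to an optimal SDP solution, with $\iota=1$, $\delta\ll\eps$ and $N=\lfloor n/n_0\rfloor$. Pad with isolated variables to reach $n$. Each player divides her share by $1+3\delta$ and writes it as $O(n^2)$ constraints, rounding the weights to multiples of $n^{-3}$. The first player does the same for the public part. Rounding changes the matrix by $O(n^{-2})$ in norm.

With probability $1-o(1)$, the weights are polynomially bounded and the instance is normalized. Its value is at least $\sdp(A)-\eps$ under $\Dy$, and at most $\val(A)+\eps$ under $\Dn$.

The players run a $p$-pass, $S$-bit algorithm on their constraints in turn, writing its state on the blackboard. After fixing its coins, we obtain a protocol with $O(pKS)$ bits and advantage at least $1/3-o(1)$. Since $d=\Theta(n)$, Theorem~\ref{thm:cc} gives $pS=\Omega(n^2)$.
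\end{proof}

The next two proofs use the same simulation.

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:psd}]
Take $\Sigma=\{\pm1\}$ and the one-variable instance $A=(c)$, with $c\in(0,1]$. Use the uniform local distribution and $\iota=0$. The solution has value $c$. Since $h(b)=2|b|-1$,
\begin{equation}\label{eq:boolean}
\gauss_0(A)=\sup_{\lambda\ge0}\Big(2\lambda\sqrt{1+c}\,\sqrt{2/\pi}-1-\lambda^2\Big)=\frac2\pi(1+c)-1 .
\end{equation}
Now let $c=1$. The players stream $\tilde A+I=\frac2N\sum_jG_jG_j^\top$. They add $I/n$, so that the matrix stays positive semidefinite after rounding. Its value is at least $2-\delta-o(1)$ under $\Dy$, and at most $4/\pi+\delta+o(1)$ under $\Dn$.
\end{proof}

\begin{remark}
For $\Sigma=\{\pm1\}$, the threshold is $\vartheta_\F(c)=\frac2\pi(1+c)-1$. The lower bound on $\vartheta_\F$ follows from \cite{Nes98} applied to $A+I$. For the upper bound, \eqref{eq:boolean} and Proposition~\ref{prop:reduction} give a hard gap, which must be consistent with Theorem~\ref{thm:main}(1).
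\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:cut}]
We use the operator from \cite{KO09}. Let $g\sim N(0,1)$, fix a small $t_0>0$, and put $c:=\E(t_0|g|-1)_+^2\in(0,1)$. For a large integer $b$, take $\Sigma=\{-1,-1+2/b,\dots,1\}$ and $A=(c)$. Use the uniform distribution on $\pm1$ and $\iota=0$. The solution has value $c$. Optimizing the variance of $\zeta$, and writing $t=\E[fg]\in[-1,1]$ for functions $f=f(g)$ with values in $[-1,1]$, we get
\[
\gauss_0(A)\le\sup_f\big((1+c)t^2-\E f^2\big)=\sup_f\big(ct^2-\E(f-tg)^2\big)\le ct_0^2 .
\]
The last step holds because $\E(f-tg)^2\ge c$ whenever $|t|\ge t_0$.

Let $J_b$ be the $b\times b$ all-ones matrix, and put $A'=(\tilde A\oplus\tilde A)\otimes J_b$. This matrix has $n=2bN$ rows. The averages of $b$ signs form the set $\Sigma$, so the Boolean maximum of $x^\top A'x$ is $2b^2N\val(\tilde A)$. It is attained with $\sum_ux_u=0$, by using opposite assignments on the two copies. Give the edge $uv$ weight $1-A'_{uv}$. The maximum cut minus half the total weight is
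\[
\tfrac14\max_x\Big(x^\top A'x-\big(\textstyle\sum_ux_u\big)^2-\tr A'+n\Big)=\tfrac12b^2N\big(\val(\tilde A)+O(1/b)\big),
\]
where the implicit constant is absolute. The ratio between the two cases exceeds $C^2$ if $t_0$ is small and then $\delta$ and $1/b$ are small.

Each $G_j$ is Gaussian under both distributions. So with probability $1-o(1)$, the entries of every share are at most $4d/N$, which is at most $1/K$ for large $C_*$. Each player can therefore stream nonnegative weights, namely $1/K$ minus her share of $A'_{uv}$. The public part also contributes nonnegative weights. Multiplying by $n^3$ and rounding gives an insertion-only multigraph stream.
\end{proof}

\section{Communication Lower Bound for the Hidden Vectors Game}\label{sec:cc}

Throughout this section and the next, constants may depend on the fixed parameters of the game, but not on $d$ or $m$.

\subsection{Rectangles and Densities}

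For a matrix $G$, let $g_G$ be the density on $\Omega^m$ of $Q(\sqrt{1-\tau}\,G\omega+\sqrt\tau\,\xi)$, with $\omega,\xi$ as in \eqref{eq:y}. For a set $R$ of matrices with $\gamma(R)>0$, let $g_R$ be the average of $g_G$ under $\gamma$ conditioned on $R$.

Since labels are positive, we can fix $\rho<1$ close to $1$ and $\eps_0\in(0,1)$ such that every $\mu_i:=\T_{1/\rho}\phi_i$ is at least $\eps_0$. Each $\mu_i$ is again a label. View $y\in(\Omega^m)^K$ as an array with columns $y_j$ and rows $y_{\cdot i}$, and use the same notation for characters. For $f_1,\dots,f_K:\Omega^m\to\R$, define
\begin{equation}\label{eq:form}
\Lambda(f_1,\dots,f_K):=\E_y\Big[\prod_i\mu_i(y_{\cdot i})\prod_jf_j(y_j)\Big]=\sum_\chi\prod_i\hat\mu_i(\chi_{\cdot i})\prod_j\hat f_j(\bar\chi_j).
\end{equation}
For a rectangle $R=R_1\times\dots\times R_K$, the definition of $\Dy$ and the self-adjointness of $\T_\rho$ give
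\begin{equation}\label{eq:ratio}
\Dy(R)=\Dn(R)\cdot\Lambda(\T_\rho g_{R_1},\dots,\T_\rho g_{R_K}).
\end{equation}

\begin{definition}
A matrix $G$ is \emph{$(\theta,\eta)$-regular} if $\|G\|\le3\sqrt{\kappa d}$ and $\|G_JG_J^\top/d-I\|\le\theta$ for every set $J$ of at most $\eta d$ rows.
\end{definition}

For every $\theta>0$ and all small enough $\eta$, a Gaussian matrix is $(\theta,\eta)$-regular with probability $1-o(1)$. This follows from (F3) and a union bound over at most $(e\kappa/\eta)^{\eta d}$ sets.

\subsection{Five Lemmas}

Put $\alpha:=\tau/(36\kappa)$, and let $\rho_0$ be given by (F1). The first two lemmas describe the density of one player.

\begin{lemma}[Integrability]\label{lem:int}
If all matrices in $R$ have norm at most $3\sqrt{\kappa d}$, and $\gamma(R)\ge e^{-Dd}$, then $\|g_R\|_{1+2\alpha}\le e^{D+1}$.
\end{lemma}

\begin{lemma}[Fourier decay]\label{lem:decay}
There is an absolute constant $C_0$ such that if $G$ is $(\theta,\eta)$-regular with $\theta\le1/2$, then $|\hat g_G(\chi)|\le(C_0\sqrt\theta)^{|\chi|}$ whenever $|\chi|\le\eta d$.
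\end{lemma}

The third lemma approximates noise by a low-degree operator. Related estimates appear in \cite{EI20}, and the change of variable in its proof follows the interpolation method of \cite{Bar16}.

\begin{lemma}[Polynomial approximation]\label{lem:approx}
There are constants $C_1\ge1$ and $\beta>0$ with the following property. For every $\ell$ there are reals $a_0=1,a_1,\dots,a_\ell\in[-C_1,C_1]$ such that $P_\ell f:=\sum_{t\le\ell}a_tf^{=t}$ satisfies, for all $f$,
\[
\|\T_\rho f-P_\ell f\|_{1+\alpha}\le C_1e^{-\beta\ell}\|f\|_{1+\alpha} .
\]
\end{lemma}

The last two lemmas use pairwise independence.

\begin{lemma}[Mixed-norm bound]\label{lem:mixed}
There is a constant $\Gamma\ge1$ such that the norm $\|f\|_\star:=\big(\sum_\chi\Gamma^{3|\chi|}|\hat f(\chi)|^3\big)^{1/3}$ satisfies, for every $s\in[K]$,
\[
|\Lambda(f_1,\dots,f_K)|\le\prod_{j<s}\|f_j\|_\infty\cdot\|f_s\|_{1+\alpha}\cdot\prod_{j>s}\|f_j\|_\star .
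\]
\end{lemma}

\begin{lemma}[Low-degree likelihood ratio]\label{lem:low}
Let $\eta>0$ be a small enough constant, let $\ell=\lfloor\eta d\rfloor$, and put $Z:=\Lambda(P_\ell g_{G_1},\dots,P_\ell g_{G_K})$. Then $\E_{\Dn}(Z-1)^2=O(d^{-1/2})$.
\end{lemma}

\subsection{Proof of Theorem~\ref{thm:cc}}

Choose $\theta\le1/2$ with $\Gamma^3C_0\sqrt\theta\le\rho_0^2$. Choose $\eta$ small enough for Lemma~\ref{lem:low}, and so that Gaussian matrices are $(\theta,\eta)$-regular with probability $1-o(1)$. Put $\ell=\lfloor\eta d\rfloor$ and $M=2(3K+5)/\alpha$. Finally, choose $\eta^*>0$ so small that $D:=2\eta^*d$ satisfies, for large $d$,
\begin{equation}\label{eq:choice}
(KM^K+2K+3)D\le\beta\ell .
\end{equation}
Call a rectangle \emph{good} if each $R_j$ consists of regular matrices and has $\gamma(R_j)\ge e^{-Dd}$. We claim that, uniformly over good rectangles,
\begin{equation}\label{eq:claim}
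\Dy(R)\ge\int_R\big(Z-o(1)\big)\,d\Dn .
\end{equation}

Write $g_j=g_{R_j}$ and $\tilde g_j=P_\ell g_j$. For large $d$, Lemma~\ref{lem:int} gives $\|g_j\|_{1+2\alpha}\le e^{2D}$. The bound of Lemma~\ref{lem:decay} passes to the average $g_j$. Applying it to one of the three factors $|\hat g_j(\chi)|$, and then using (F1), we obtain
\[
\|\tilde g_j\|_\star^3\le C_1^3\sum_{|\chi|\le\ell}\big(\Gamma^3C_0\sqrt\theta\big)^{|\chi|}|\hat g_j(\chi)|^2\le C_1^3\|\T_{\rho_0}g_j\|_2^2\le C_1^3e^{4D}.
\]
In particular, $\|\tilde g_j\|_\star\le C_1e^{2D}$.

Now truncate at increasing heights. Let $D_j=M^jD$ and $f_j:=\min\{\T_\rho g_j,e^{D_j}\}$. Then
\[
\|\T_\rho g_j-f_j\|_{1+\alpha}^{1+\alpha}\le e^{-\alpha D_j}\|g_j\|_{1+2\alpha}^{1+2\alpha}.
\]
Together with Lemma~\ref{lem:approx}, this gives $\|f_j-\tilde g_j\|_{1+\alpha}\le e^{4D-\alpha D_j/2}+C_1e^{2D-\beta\ell}$. By telescoping,
\[
\Lambda(f_1,\dots,f_K)-\Lambda(\tilde g_1,\dots,\tilde g_K)=\sum_{s=1}^K\Lambda(f_1,\dots,f_{s-1},\,f_s-\tilde g_s,\,\tilde g_{s+1},\dots,\tilde g_K).
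\]
By Lemma~\ref{lem:mixed}, the $s$-th term has absolute value at most
\[
e^{KM^{s-1}D}\cdot\big(e^{4D-\alpha M^sD/2}+C_1e^{2D-\beta\ell}\big)\cdot\big(C_1e^{2D}\big)^K=O(e^{-D}).
\]
The last step uses the choice of $M$ for the first summand and \eqref{eq:choice} for the second.

The form $\Lambda$ has a nonnegative kernel, and $0\le f_j\le\T_\rho g_j$. So \eqref{eq:ratio} yields
\[
\Dy(R)/\Dn(R)\ge\Lambda(f_1,\dots,f_K)\ge\Lambda(\tilde g_1,\dots,\tilde g_K)-o(1).
\]
By multilinearity, $\Lambda(\tilde g_1,\dots,\tilde g_K)$ is the average of $Z$ over $R$. This proves \eqref{eq:claim}.

It suffices to consider deterministic protocols. One with at most $\eta^*d^2$ bits partitions the inputs into at most $2^{\eta^*d^2}$ rectangles, on each of which its output is constant. Remove the irregular matrices from every factor, and discard the resulting rectangles that are not good. The $\Dn$-mass lost is at most $o(1)+2^{\eta^*d^2}e^{-2\eta^*d^2}=o(1)$. Summing \eqref{eq:claim} over the remaining rectangles with output $b$ gives
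\[
\Dy[\text{output }b]\ge\Dn[\text{output }b]-\E_{\Dn}|Z-1|-o(1).
\]
By Lemma~\ref{lem:low}, the error is $o(1)$. This holds for both outputs, so the advantage is $o(1)$.\qed

\section{Proofs of the Analytic Lemmas}\label{sec:lemmas}

\subsection{Integrability from Transport}

\begin{proof}[Proof of Lemma~\ref{lem:int}]
Let $a=1+18\kappa/\tau$, which is the exponent conjugate to $1+2\alpha$. Fix $f\ge0$ on $\Omega^m$ with $\|f\|_a=1$. It suffices to show that $\E[fg_R]\le e^{D+1}$. For $x\in\R^m$, put
\[
u(x):=\E_\xi f\big(Q(\sqrt{1-\tau}\,x+\sqrt\tau\,\xi)\big),\qquad v(x):=\E_\xi f^a\big(Q(\sqrt{1-\tau}\,x+\sqrt\tau\,\xi)\big).
\]
Both functions are positive and continuous, and $\int v\,d\gamma=1$. H\"older's inequality, applied to the density ratio of two shifted Gaussians, gives
\[
\ln u(x)\le\frac1a\ln v(x')+\frac{|x-x'|^2}{2\tau(a-1)} .
\]
Fix $G\in R$, and take $x=G\omega$ and $x'=G\omega'/|\omega'|$. Then $|x-x'|^2\le18\kappa d\,\big(|\omega-\omega'|^2+(|\omega'|-1)^2\big)$, and so
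\[
\ln u(G\omega)\le\frac1a\ln v\Big(\frac{G\omega'}{|\omega'|}\Big)+\frac d2(|\omega'|-1)^2+\frac d2|\omega-\omega'|^2 .
\]
The vector $\sqrt d\,\omega$ is a standard Gaussian, and $\E(|\omega'|-1)^2\le\E(|\omega'|^2-1)^2=2/d$. By (F2),
\[
\E_\omega u(G\omega)\le e^{1+X(G)/a},
\]
where $X(G)$ is the average of $\ln v(Go)$ over uniform unit vectors $o$.

Let $o_1,\dots,o_d$ be a uniformly random orthonormal basis. For Gaussian $G$, the vectors $Go_t$ are independent standard Gaussians. Jensen's inequality gives
\[
\E_{G\sim\gamma}\,e^{dX(G)}\le\E\prod_{t=1}^dv(Go_t)=1 .
\]
Conditioned on $R$, this expectation is at most $e^{Dd}$. By Jensen's inequality again, $\E_{G\in R}\,e^{X(G)/a}\le e^{D/a}$. Therefore $\E[fg_R]=\E_{G\in R}\E_\omega u(G\omega)\le e^{D+1}$.
\end{proof}

\subsection{Fourier Decay from Regularity}

\begin{proof}[Proof of Lemma~\ref{lem:decay}]
Let $J$ be the support of $\chi$, and assume $t=|J|\ge1$. The vector $z=\sqrt{1-\tau}\,G\omega+\sqrt\tau\,\xi$, restricted to $J$, is a centered Gaussian whose covariance is within $\theta$ of $I$. So we can write
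\[
z_J=\sqrt{1-\theta}\,\zeta+\sqrt\theta\,w,
\]
where $\zeta$ is standard and $w$ is an independent centered Gaussian with covariance at most $2I$.

Given $w$, the coordinates of $z_J$ are independent. Coordinate $i$ is within total variation distance $O(\sqrt\theta\,(1+|w_i|))$ of $N(0,1)$. Each $\chi_i\circ Q$, for $i\in J$, is bounded by $1$ and has mean zero under $N(0,1)$. By the AM--GM and Cauchy--Schwarz inequalities,
\[
|\hat g_G(\chi)|\le O(\sqrt\theta)^t\,\E\prod_{i\in J}(1+|w_i|)\le O(\sqrt\theta)^t\,\E\big(1+|w|/\sqrt t\big)^t .
\]
The last expectation is $O(1)^t$, because the $L^t$ norm of $|w|$ is $O(\sqrt t)$.
\end{proof}

\subsection{Approximating the Noise Operator}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
On one coordinate, $\T_z$ is affine in $z$. So the set of $z\in\mathbb C$ for which it is a contraction on complex $L^{1+\alpha}(\Omega)$ is convex. This set contains $1$. It also contains the disc $|z|\le\rho_0$, where (F1) gives $\|\T_zf\|_{1+\alpha}\le\|\T_zf\|_2\le\|f\|_{1+\alpha}$.

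Let $\mathcal O$ be the interior of the convex hull of this disc and the point $1$. It contains $0$ and $\rho$, and it lies in the unit disc. Applying the bound one coordinate at a time shows that $\T_z$ is a contraction on $L^{1+\alpha}(\Omega^m)$ for all $z\in\mathcal O$.

Let $\varphi$ be the conformal map from the unit disc onto $\mathcal O$ with $\varphi(0)=0$ and $\varphi'(0)>0$. By symmetry it has real Taylor coefficients, and $\varphi(\lambda_0)=\rho$ for some $\lambda_0\in(0,1)$. The function
\[
\lambda\longmapsto\T_{\varphi(\lambda)}f=\sum_t\varphi(\lambda)^tf^{=t}
\]
is holomorphic on the unit disc, with norm at most $\|f\|_{1+\alpha}$. By Cauchy's estimate, its Taylor coefficients obey the same bound.

Define $P_\ell f$ to be its Taylor polynomial of degree $\ell$, evaluated at $\lambda_0$. The error is at most $\lambda_0^{\ell+1}\|f\|_{1+\alpha}/(1-\lambda_0)$. The multiplier $a_t$ is the corresponding Taylor polynomial of $\varphi^t$ at $\lambda_0$. It equals $1$ for $t=0$ and vanishes for $t>\ell$. Since $|\varphi|\le1$, it has absolute value at most $1/(1-\lambda_0)$.
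\end{proof}

\subsection{The Mixed-Norm Bound}

We first need an inequality of the same type as Finner's \cite{Fin92}. Define a kernel $\mathsf k$ on the characters of $\Omega^K$. It is $1$ on the trivial character, $\delta_0:=\frac13(2q)^{-K}$ on characters with at least three nontrivial entries, and $0$ otherwise. For every finite set $J$ and all nonnegative functions $A_1,\dots,A_K$ on the characters of $\Omega^J$,
\begin{equation}\label{eq:finner}
\sum_\chi\prod_{i\in J}\mathsf k(\chi_{\cdot i})\prod_jA_j(\chi_j)\le\prod_j\|A_j\|_{\ell^3}.
\end{equation}
For $|J|=1$, scale so that every norm is $1$. Let $b$ be the largest value of any $A_j$ at a nontrivial character. The trivial term is at most $(1-b^3)^{1/3}\le1-b^3/3$. The other terms sum to at most $(2q)^K\delta_0b^3=b^3/3$. For larger $J$, fix one row and apply the induction hypothesis to the others. Then apply the case $|J|=1$ to the resulting $\ell^3$ norms.

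\begin{proof}[Proof of Lemma~\ref{lem:mixed}]
Set $\Gamma:=(\eps_0\rho_0^K\delta_0)^{-1}$. Let $\bar\mu_i$ be the average of $\mu_i$ over the coordinates $j>s$. Split
\[
\mu_i=(1-\eps_0)\,\mu_i'+\eps_0\,\mu_i'',\qquad\mu_i':=\frac{\bar\mu_i-\eps_0}{1-\eps_0},\qquad\mu_i'':=1+\frac{\mu_i-\bar\mu_i}{\eps_0}.
\]
The function $\mu'_i$ is a density that depends only on the first $s$ coordinates and has uniform one-coordinate marginals. The function $\mu_i''$ has mean $1$, and its Fourier coefficients have size at most $1/\eps_0$. Every nontrivial character in its expansion has at least three nontrivial entries, one of which has index greater than $s$.

Choose $J\subseteq[m]$ by including each row with probability $\eps_0$. For each row $i\notin J$, sample its first $s$ coordinates from $\mu'_i$. For $j\le s$, let $f'_j:\Omega^J\to\R$ be the resulting restriction of $f_j$. For $j>s$, let $f'_j$ be the average of $f_j$ over the coordinates outside $J$. Expanding the product in \eqref{eq:form} gives
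\[
\Lambda(f_1,\dots,f_K)=\E\sum_\chi\prod_{i\in J}\widehat{\mu_i''}(\chi_{\cdot i})\prod_j\widehat{f'_j}(\bar\chi_j).
\]
Define $A_j(\chi):=\rho_0^{|\chi|}|\widehat{f'_j}(\bar\chi)|$ for $j\le s$, and $A_j(\chi):=\Gamma^{|\chi|}|\widehat{f'_j}(\bar\chi)|$ for $j>s$. When we rewrite a nonzero term using the $A_j$, each nontrivial row contributes a factor of at most $\eps_0^{-1}\rho_0^{-K}\Gamma^{-1}=\delta_0$. By \eqref{eq:finner}, the inner sum has absolute value at most $\prod_j\|A_j\|_{\ell^3}$.

For $j>s$, we have $\|A_j\|_{\ell^3}\le\|f_j\|_\star$. For $j\le s$, (F1) gives
\[
\|A_j\|_{\ell^3}\le\|A_j\|_{\ell^2}=\|\T_{\rho_0}f'_j\|_2\le\|f'_j\|_{1+\alpha}.
\]
For $j<s$, bound this by $\|f_j\|_\infty$. The values that restrict $f_s$ are independent and uniform, so $\E\|f'_s\|_{1+\alpha}\le\|f_s\|_{1+\alpha}$. Taking expectations proves the lemma.
\end{proof}

\subsection{The Low-Degree Likelihood Ratio}

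\begin{proof}[Proof of Lemma~\ref{lem:low}]
Call row $i$ \emph{active} in $\chi$ if $\chi_{\cdot i}$ is nontrivial. By \eqref{eq:form},
\[
Z-1=\sum_\chi b_\chi\,\E_{\omega,\xi}\,\chi(y),\qquad|b_\chi|\le C_1^K,
\]
where $y$ is given by \eqref{eq:y}. The sum runs over characters with between $1$ and $K\ell$ active rows, each of which has at least three odd entries.

Expand $\E(Z-1)^2$ using an independent copy $(\omega',\xi')$, which defines $y'$ from the same matrices. Given $\omega$ and $\omega'$, the pairs $(y_{j,i},y'_{j,i})$ are independent over all $(j,i)$. An odd character of $y_{j,i}$ or of $y'_{j,i}$ has mean zero. So a pair $(\chi,\chi')$ contributes only if the two characters have the same active rows.

Let $\Delta:=\max_j|\ip{\omega_j}{\omega'_j}|/(|\omega_j||\omega'_j|)$. The Gaussians $z_{j,i}$ and $z'_{j,i}$ have correlation at most $\Delta$ in absolute value. By (F4), each active row contributes a factor of at most $\Delta^3$.

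A coordinate $o_1$ of a uniform unit vector in $\R^d$ satisfies $\E|o_1|^a\le(a/d)^{a/2}$ for $a\ge2$. Hence $\E\Delta^{3t}\le K(3t/d)^{3t/2}$. Using $\binom mt\le(e\kappa d/t)^t$, we get
\[
\E(Z-1)^2\le KC_1^{2K}\sum_{t=1}^{K\ell}\binom mt(2q)^{2Kt}\Big(\frac{3t}d\Big)^{3t/2}\le KC_1^{2K}\sum_{t=1}^{K\ell}\Big(C_2\sqrt{t/d}\Big)^t,
\]
where $C_2$ depends only on $K,q,\kappa$. If $C_2\sqrt{K\eta}\le1/2$, the last sum is at most $\sum_tC_2\sqrt{t/d}\;2^{1-t}=O(d^{-1/2})$.
\end{proof}

\end{document}
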